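\documentclass[12pt]{amsart}

\title{Ramsey structures and automatic continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\fra}{Fra\"\i ss\'e }
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\f}{\mathcal{F}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\rest}{\restriction}

\begin{document}

\begin{abstract}
We study the following question: if the automorphism group of a \fra limit in a finite relational language is extremely amenable, is every homomorphism from it to a separable group continuous? The usual route to such a statement goes through ample generics, which the familiar ordered structures do not have. We give a positive answer for all limits that are binary and finitely bounded, and for all limits that are distal. It suffices, more generally, that the limit has a precompact Ramsey expansion. All these structures have the small index property. In the extremely amenable case, every action of the group by homeomorphisms of a compact metrizable space has a fixed point, and the group is a product of five dense subgroups that have ample generics in finer Polish topologies.
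\end{abstract}

\maketitle

\section{Introduction}

We are interested in the following question: if $M$ is a \fra limit in a finite relational language, and $\Aut(M)$ is extremely amenable, must the topology of $\Aut(M)$ be determined by its algebraic structure?

A Polish group has the \emph{automatic continuity property} if every homomorphism from it to a separable topological group is continuous. It has the \emph{small index property} if every subgroup of index less than $2^{\aleph_0}$ is open. A group that is extremely amenable and has the automatic continuity property fixes a point in every action by homeomorphisms of a compact metrizable space, whether or not the action is assumed to be continuous. Rosendal and Solecki \cite{RS} showed that $\Aut(\mathbb{Q},<)$ is such a group.

Kechris and Rosendal \cite{KR} proved that both properties follow from ample generics, that is, from the existence of a comeager diagonal conjugacy class in every dimension. With the above fixed point property in mind, Kwiatkowska and Malicki \cite{KM} asked whether a non-archimedean Polish group can be extremely amenable and have ample generics. They also ruled out the natural candidates. The automorphism groups of the universal ordered graph, tournament, poset and boron tree already fail to have a comeager diagonal conjugacy class of pairs. For such groups, automatic continuity has to come from somewhere else.

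Behind this stands an older problem: does every \fra limit in a finite relational language have the small index property? See \cite[Section 5]{Ma}. The property holds for the pure set \cite{DNT}, the rationals \cite{Tr}, certain trees \cite{DHM}, the random graph and $\omega$-stable $\omega$-categorical structures \cite{HHLS}, and free amalgamation structures \cite{He,SS}. These proofs either obtain generic tuples by extending partial automorphisms to finite structures, which a linear ordering forbids, or work with automorphisms that have disjoint supports. For $\omega$-categorical structures in infinite languages the property can fail, see \cite{EH,Ma}.

Our main result covers two general classes of structures. All the notions in it are defined in the next section.

\begin{theorem}\label{th:main}
Let $M$ be the limit of a \fra class $\f$ in a finite relational language, and suppose that $M$ has a precompact Ramsey expansion. Assume that
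\begin{enumerate}
\item the language is binary and $\f$ is finitely bounded, or
\item $M$ is distal.
\end{enumerate}
Then $\Aut(M)$ has the automatic continuity property and the small index property.
\end{theorem}

The assumption about expansions holds when $\Aut(M)$ is extremely amenable. In general, it is equivalent to metrizability of the universal minimal flow (Zucker \cite{Z}). Bodirsky, Pinsker and Tsankov \cite{BPT} asked whether limits in finite relational languages always have Ramsey expansions; see \cite{BHJN} for a recent discussion, and for counterexamples in languages with function symbols. The proof of Theorem \ref{th:main} uses no classification of homogeneous structures, no extension property for partial automorphisms, and no canonical way of amalgamating. Case (1) includes the universal ordered graph, tournament and poset, and every finitely bounded homogeneous directed graph. Case (2) includes the universal ordered boron tree. The theorem does not settle the question in full, since it says nothing about structures of higher arity that are not distal.

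First, we exhaust $M$ by a chain of infinite subsets, which we regard as small, and consider the group $\Lambda$ of automorphisms that respect the chain. Small sets are large enough to contain whole orbits. For this reason $\Lambda$ has non-meager diagonal conjugacy classes in every dimension, even if $M$ is ordered, and it has automatic continuity (Theorem \ref{th:Lambda}). This step adapts the method that Lascar and Shelah \cite{LS} used for uncountable saturated structures, and Lascar \cite{La} for arithmetically saturated models of arithmetic. It ends with the tree argument of \cite{HHLS,KR}. The group $\Lambda$ is dense in $\Aut(M)$, but its topology is finer, and one such group does not suffice.

Next, we study pairs of infinite sets that realize only finitely many types over each other. We show that in both cases of Theorem \ref{th:main} the mutual position of such sets is controlled by a finite set (Propositions \ref{pr:binary} and \ref{pr:distal}). With the help of the Ramsey expansion, either set can then be enlarged at will without losing the property (Lemma \ref{le:extend}).

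Finally, we build two chains that stay in this position with respect to each other. For the resulting groups $\Lambda_1$ and $\Lambda_2$ we prove (Theorem \ref{th:product}) that $UVUVU$ is a neighborhood of the identity in $\Aut(M)$, for all open subgroups $U\leq\Lambda_1$ and $V\leq\Lambda_2$. Theorem \ref{th:main} follows at once. The Baire category argument used here is of the kind that appears in proofs of simplicity, such as \cite{TZ}.

\section{Definitions}

If $H$ is a group of permutations of a set, and $A$ is a subset of that set, then $H_A$ denotes the pointwise stabilizer of $A$. A subset $W$ of a group is \emph{symmetric} if $W=W^{-1}$, and \emph{$\sigma$-syndetic} if countably many left translates of $W$ cover the group. A Polish group is \emph{$k$-Steinhaus} if $W^k$ is a neighborhood of the identity for every symmetric $\sigma$-syndetic set $W$.

\begin{theorem}[Rosendal-Solecki {\cite[Proposition 2]{RS}}]\label{th:RS}
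A Polish group that is $k$-Steinhaus for some $k$ has the automatic continuity property.
\end{theorem}

\begin{lemma}\label{le:syndetic}
If $W$ is symmetric and $\sigma$-syndetic in a group $G$, and $H\leq G$, then $W^2\cap H$ is symmetric and $\sigma$-syndetic in $H$.
\end{lemma}

\begin{proof}
If $h\in gW\cap H$, then $g\in hW$, so $gW\cap H\subseteq h(W^2\cap H)$.
\end{proof}

Throughout, $L$ is a finite relational language, $\f$ is a \fra class of $L$-structures with an infinite limit $M$, and $G=\Aut(M)$. The theory of $M$ eliminates quantifiers, and there are finitely many types in each finite tuple of variables.

The language is \emph{binary} if all its symbols have arity at most $2$. The class $\f$ is \emph{finitely bounded} if there is $N$ such that a finite $L$-structure belongs to $\f$ as soon as all its substructures with at most $N$ elements do. We say that $M$ is \emph{distal} if for every $k$ there is $l$ with the following property: for every finite $A\subseteq M$ and every $k$-tuple $b$ there is $A_0\subseteq A$ such that $|A_0|\leq l$, and $\tp(b/A_0)$ implies $\tp(b/A)$. In our setting this agrees with the notion introduced by Simon \cite{Si}, by \cite[Theorem 21]{CS}. We use only the definition just given.

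A topological group is \emph{extremely amenable} if each of its continuous actions on a non-empty compact space has a fixed point. We say that $M$ \emph{has a precompact Ramsey expansion} if $G$ has a closed subgroup $G^*$ that is extremely amenable, and has finitely many orbits on $M^k$ for every $k$. The name comes from the correspondence in \cite{KPT}. Open subgroups of extremely amenable groups are extremely amenable \cite[Lemma 13]{BPT}. Hence $G^*_C$ has the same two properties for every finite $C\subseteq M$.

We fix an $\aleph_1$-saturated and strongly $\aleph_1$-homogeneous elementary extension $\UU$ of $M$. A structure is \emph{admissible} if it is countable, and all its finite substructures belong to $\f$. Every admissible structure embeds in $M$, and every isomorphism between countable subsets of $\UU$ extends to an automorphism of $\UU$. In particular, any two admissible structures can be amalgamated over a common substructure. Types in an admissible structure are computed by embedding it in $\UU$; the result does not depend on the embedding. A set of formulas is \emph{consistent} if each of its finite subsets is realized in $\UU$. All subsets of $\UU$ that we consider are countable. For $A,B\subseteq\UU$ we regard $\tp(B/A)$ as a type in variables $(x_b)_{b\in B}$. Automorphisms act on types by moving the parameters.

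We will work with infinite structures, and we need to have only countably many of them. To this end, fix a countable elementary submodel $\mathfrak{S}$ of $(H(\omega_2),\in)$ that contains $L$ and a countable set of representatives of $\f$. An object is \emph{coded} if it belongs to $\mathfrak{S}$. Thus there are countably many coded objects. Elements of a countable coded set are coded. So is everything that is defined from finitely many coded objects, such as unions, restrictions, compositions and types. Moreover, suppose that there exists a countable structure, equipped with some subsets and maps, that has a given property with coded parameters. Then there exists a coded one. We refer to this last fact as \emph{elementarity}.

\section{One chain of small sets. Large conjugacy classes}

In this section we make no additional assumptions on $M$.

\subsection{The group of a chain}
A \emph{chain} in $M$ is an increasing sequence $(A_n)$ of substructures such that each $A_n$ is coded, and $M=\bigcup_n A_n$. The structure $M$ itself need not be coded. A set is \emph{small} if it is a coded subset of some $A_n$. Finite subsets of $M$ are small, and so are finite unions of small sets. The chain is \emph{rich} if for every $n$, and every coded admissible $E\supseteq A_n$, there is a coded embedding of $E$ into some $A_m$ that is the identity on $A_n$. Copies of $M$ with rich chains will be constructed in Proposition \ref{pr:chains}.

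Fix a rich chain $(A_n)$. Let $\Lambda$ be the group of all $g\in G$ such that, for every small $A$, the maps $g\rest A$ and $g^{-1}\rest A$ are coded and have small ranges. We give $\Lambda$ the group topology in which the subgroups $\Lambda_A$, for small $A$, form a basis at the identity.

\begin{lemma}\label{le:basic}
\leavevmode
\begin{enumerate}
\item The group $\Lambda$ is Polish, and its inclusion in $G$ is continuous.
\item If $A$ is small, and $E\supseteq A$ is coded and admissible, then there is a coded embedding of $E$ onto a small set that is the identity on $A$.
\item Every coded isomorphism between small sets extends to an element of $\Lambda$. In particular, $\Lambda$ is dense in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\Omega$ be the countable set of coded maps $\omega\to M$ with small range. The group $\Lambda$ acts faithfully on $\Omega$ by composition, and its topology is the one induced from $\Sym(\Omega)$. If a sequence $(\lambda_k)$ in $\Lambda$ converges in $\Sym(\Omega)$, then $\lambda_k$ and $\lambda_k^{-1}$ are eventually constant on every small set. Their pointwise limit belongs to $\Lambda$, so $\Lambda$ is closed in $\Sym(\Omega)$. The inclusion is continuous because finite sets are small.

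(2) Take $n$ with $A\subseteq A_n$, and apply richness to a coded amalgam of $E$ and $A_n$ over $A$.

(3) Let $f\colon A\to A'$ be such an isomorphism, and let $A\subseteq A_n$. There are a coded $E\supseteq A'$, and a coded isomorphism $A_n\to E$ extending $f$. By (2), $f$ extends to a coded embedding of $A_n$ with small range. Apply this alternately to the map and to its inverse, and take the union.
\end{proof}

\subsection{Generic tuples}
Fix $n\geq 1$. A \emph{system} is an admissible structure $E$ together with an $n$-tuple $\bar{\delta}$ of automorphisms of $E$. Systems are the countable models of a universal theory, in the language with additional function symbols for $\delta_i$ and $\delta_i^{-1}$. A system is \emph{closed} if it is an existentially closed model of that theory.

\begin{lemma}\label{le:closed}
If $p_1,\ldots,p_n$ are partial automorphisms of an admissible structure $A$, then there is a closed system $(E,\bar\delta)$ with $A\subseteq E$ and $p_i\subseteq\delta_i$. Any two systems extending a closed system can be amalgamated over it.
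\end{lemma}

\begin{proof}
Embed $A$ in $\UU$, extend each $p_i$ to an automorphism of $\UU$, and close $A$ under the group they generate. The resulting system, like every countable model of a universal theory, embeds in a countable existentially closed one \cite[Section 8.2]{Ho}.

Suppose that two extensions of a closed system $E$ have no amalgam. By compactness, there are quantifier-free formulas $\varphi_1(x)$ and $\varphi_2(y)$ with parameters in $E$, satisfied in the first and the second extension respectively, that are not both satisfied in any extension of $E$. As $E$ is closed, $\varphi_1$ is satisfied in $E$. So both formulas are satisfied in the second extension, a contradiction.
\end{proof}

A \emph{base} for $\bar\gamma\in\Lambda^n$ is a small set $E$ such that $\gamma_i[E]=E$ for all $i$, and $(E,\bar\gamma\rest E)$ is closed. The tuple $\bar\gamma$ is \emph{generic} if
\begin{itemize}
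\item[(a)] every small set is contained in a base for $\bar\gamma$, and
\item[(b)] for every base $E$, and every coded system $(E',\bar\delta)$ extending $(E,\bar\gamma\rest E)$, there is a coded embedding of $(E',\bar\delta)$ into $(M,\bar\gamma)$ that has small range and is the identity on $E$.
\end{itemize}

\begin{lemma}\label{le:generic}
\leavevmode
\begin{enumerate}
\item Generic tuples form a dense $G_\delta$ subset of $\Lambda^n$, invariant under diagonal conjugation.
\item Let $\bar\gamma$, $\bar\gamma'$ be generic, with bases $E$, $E'$. Then every coded isomorphism of $(E,\bar\gamma\rest E)$ onto $(E',\bar\gamma'\rest E')$ extends to $\lambda\in\Lambda$ with $\lambda\bar\gamma\lambda^{-1}=\bar\gamma'$.
\item If $\bar\gamma$ is generic or empty, then $(\bar\gamma,\delta)$ is generic for comeager many $\delta\in\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Invariance is clear. Fix a small set $A$. The tuples that have a base containing $A$ form an open set. To see that it is dense, note that a basic open set is given by coded partial automorphisms $p_1,\ldots,p_n$ of a small set $A'\supseteq A$. By Lemma \ref{le:closed} and elementarity, they extend to a coded closed system. By Lemma \ref{le:basic}, we can assume that its underlying set is small, and extend its automorphisms to elements of $\Lambda$.

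Now fix a coded closed system $(E,\bar\delta_0)$ with $E$ small, and a coded extension $(E',\bar\delta)$ of it. The tuples that either do not extend $\bar\delta_0$, or admit an embedding as in (b), form an open set. To see that it is dense, take a non-empty open set of tuples extending $\bar\delta_0$. By the previous paragraph, it contains all tuples that extend some coded system $(E'',\bar\delta'')\supseteq(E,\bar\delta_0)$ with $E''$ small. Take a coded amalgam of $(E'',\bar\delta'')$ and $(E',\bar\delta)$ over $E$. Embed it onto a small set by a coded map fixing $E''$, and extend its automorphisms to elements of $\Lambda$. The resulting tuple is as required.

The generic tuples are the intersection of these countably many dense open sets.

(2) Let $f$ be the given isomorphism, and let $A$ be small. By (a), there is a base $E_1\supseteq E\cup A$ for $\bar\gamma$. By (b) for $\bar\gamma'$, the map $f$ extends to a coded embedding of $(E_1,\bar\gamma\rest E_1)$ into $(M,\bar\gamma')$ with small range. This range is a base for $\bar\gamma'$. Now go back and forth.

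(3) For the empty tuple this is (1). Otherwise, by (1) and the Kuratowski-Ulam theorem, the set of $\bar\gamma\in\Lambda^n$ that satisfy the conclusion is comeager. It is also invariant under conjugation. By (2), the conjugacy class of a generic tuple contains all generic tuples that agree with it on a given base. So this class is non-meager, and therefore it is contained in that set.
\end{proof}

\begin{theorem}\label{th:Lambda}
Let $W\subseteq\Lambda$ be symmetric and non-meager, and suppose that fewer than $2^{\aleph_0}$ left translates of $W$ cover $\Lambda$. Then $W^{12}$ is a neighborhood of the identity. In particular, $\Lambda$ is $12$-Steinhaus, and it has the small index property.
\end{theorem}

\begin{proof}
The last sentence follows from the first one. Indeed, $\sigma$-syndetic sets are non-meager, and so are subgroups of index less than $2^{\aleph_0}$ \cite[Theorem 4.1]{HHLS}.

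There are $w\in W$ and a small set $D$ such that $W$ is non-meager in every non-empty open subset of $w\Lambda_D$. Then $W^2$ is non-meager in every non-empty open subset of $\Lambda_D$. If $W^6$ is comeager in a non-empty open set, then $W^6$ meets $gW^6$ for all $g$ close to the identity, and we are done. So assume that $\Lambda\setminus W^6$ is non-meager in every non-empty open set.

\smallskip
\noindent\textbf{Claim.} Let $\bar\gamma$ be generic or empty, and let $A$ be small. There are $\delta_0\in W^2$, $\delta_1\notin W^6$ and $h\in\Lambda_A$ such that $(\bar\gamma,\delta_0)$ and $(\bar\gamma,\delta_1)$ are generic, $h$ commutes with $\bar\gamma$, and $h\delta_1h^{-1}=\delta_0$.
\smallskip

To prove the claim, use Lemma \ref{le:generic}(3) to pick $\delta\in\Lambda_D$ with $(\bar\gamma,\delta)$ generic. Let $E\supseteq A\cup D$ be a base for this tuple. The open set $\delta\Lambda_E$ is contained in $\Lambda_D$. So it contains $\delta_0\in W^2$ and $\delta_1\notin W^6$ such that both $(\bar\gamma,\delta_i)$ are generic. The set $E$ is a base for both tuples, and they agree on it. Lemma \ref{le:generic}(2), applied to the identity map of $E$, gives $h$.

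We now define tuples $\bar\gamma_s$ and elements $f_s\in\Lambda$ for all finite binary sequences $s$. Start with the empty tuple and the identity. Given $\bar\gamma_s$ and $f_s$, apply the claim to $\bar\gamma_s$ and $A_{|s|}\cup f_s^{-1}[A_{|s|}]$ to get $\delta_{s0}$, $\delta_{s1}$ and $h_s$. Put
\[ \bar\gamma_{si}=(\bar\gamma_s,\delta_{si}),\qquad f_{s0}=f_s,\qquad f_{s1}=f_sh_s. \]
Then $f_{si}$ and $f_{si}^{-1}$ agree on $A_{|s|}$ with $f_s$ and $f_s^{-1}$, respectively. Hence $f_\alpha=\lim_n f_{\alpha\rest n}$ exists in $\Lambda$ for every $\alpha\in 2^\omega$. If $\alpha$ extends $si$, then $f_{si}^{-1}f_\alpha$ is a limit of products of elements that commute with $\delta_{si}$. Therefore
\[ f_\alpha\delta_{si}f_\alpha^{-1}=f_{si}\delta_{si}f_{si}^{-1}=f_s\delta_{s0}f_s^{-1}. \]
There are $\alpha\neq\beta$ such that $f_\alpha$ and $f_\beta$ lie in the same left translate of $W$, so that $f_\beta^{-1}f_\alpha\in W^2$. We can assume that $\alpha$ extends $s0$, and $\beta$ extends $s1$. Then
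\[ \delta_{s1}=(f_\beta^{-1}f_\alpha)\,\delta_{s0}\,(f_\beta^{-1}f_\alpha)^{-1}\in W^6, \]
a contradiction.
\end{proof}

The next proposition is not needed for Theorem \ref{th:main}.

\begin{proposition}\label{pr:ample}
If $G$ is extremely amenable, then $\Lambda$ has ample generics.
\end{proposition}

\begin{proof}
The extremely amenable group $G\times G$ acts continuously, by permuting variables, on the compact space of complete types of pairs of enumerated copies of $M$. A fixed point gives copies $M',M''\subseteq\UU$ such that, for tuples $a$ from $M'$ and $b$ from $M''$, the type of $(a,b)$ depends only on the types of $a$ and of $b$. Embed two given systems $(E,\bar\delta)$, $(E',\bar\delta')$ in $M'$ and $M''$, respectively. Then each $\delta_i\cup\delta'_i$ is an automorphism of $E\cup E'$. So any two systems embed in a common one.

Let $\bar\gamma,\bar\gamma'\in\Lambda^n$ be generic. Choose a base for each, and embed both bases in one coded closed system. By (b), both tuples have a base isomorphic to this system. So they are conjugate by Lemma \ref{le:generic}(2).
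\end{proof}

\section{Pairs of sets. Finite rank}

A pair $(A,B)$ of subsets of $\UU$ has \emph{finite rank} if, for every $k$, the $k$-tuples from $B$ realize only finitely many types over $A$. This property passes to subsets of $A$ and $B$. For example, two subsets of $(\mathbb{Q},<)$ form a pair of finite rank exactly when they alternate finitely many times.

For an atomic formula $\varphi(x,y)$, consider the matrix of truth values of $\varphi(b,a)$, whose rows are indexed by tuples $b$ from $B$, and columns by tuples $a$ from $A$. By quantifier elimination and finiteness of $L$, the pair $(A,B)$ has finite rank if and only if each of these matrices has finitely many distinct rows. A zero-one matrix has finitely many distinct rows if and only if it has finitely many distinct columns. Thus, $(A,B)$ has finite rank if and only if $(B,A)$ does.

Let $A,A',B\subseteq\UU$. We say that a finite set $C\subseteq\UU$ \emph{controls $B$ over $A$ and $A'$} if the set of formulas
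\[ \bigcup_{\sigma\in\Aut(\UU)_C}\sigma\big(\tp(B/A)\cup\tp(B/A')\big) \]
is consistent. Informally, however we move $A$ and $A'$ while keeping $C$ fixed, there is still room for a copy of $B$ that sees each of them as $B$ did. The copy is not required to have any particular type over $C$.

\subsection{The binary case}

\begin{proposition}\label{pr:binary}
Suppose that $L$ is binary, and $\f$ is finitely bounded.
\begin{enumerate}
\item If $(A,B)$ has finite rank, and $F$ is finite, then $(A\cup F,B\cup F)$ has finite rank.
\item If $(A,B)$ and $(A',B)$ have finite rank, then some finite $C\subseteq B$ controls $B$ over $A$ and $A'$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Each matrix of the new pair differs from a matrix of the old pair by finitely many additional rows and columns.

(2) Let $N\geq 3$ witness that $\f$ is finitely bounded. Color each point of $B$ by its type over $A\cup A'$. Since $L$ is binary, there are finitely many colors. So there is a finite $C\subseteq B$ such that for all $b_1,\ldots,b_k\in B$, with $k\leq N$, there are $c_1,\ldots,c_k\in C$ satisfying
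\begin{equation}\label{eq:witness}
\tp(c_1,\ldots,c_k)=\tp(b_1,\ldots,b_k),\quad\text{and $c_i$ has the color of $b_i$ for all $i$.}
\end{equation}

Take $b_1,\ldots,b_m\in B$, points $a_1,\ldots,a_n\in A\cup A'$, and $\sigma_1,\ldots,\sigma_n\in\Aut(\UU)_C$. As $L$ is binary, it is enough to find points $x_1,\ldots,x_m,y_1,\ldots,y_n$ such that
\[ \tp(x_i,x_{i'})=\tp(b_i,b_{i'}),\qquad \tp(x_i,y_j)=\tp(b_i,a_j),\qquad \tp(y_j,y_{j'})=\tp(\sigma_ja_j,\sigma_{j'}a_{j'}) \]
for all indices. Indeed, an automorphism will then send each $y_j$ to $\sigma_ja_j$.

The conditions on any $N$ of these variables can be met. To see this, put $y_j=\sigma_ja_j$, and put $x_i=c_i$, where the $c_i$ are chosen as in \eqref{eq:witness} for the $b_i$ involved. This works because
\[ \tp(c_i,\sigma_ja_j)=\tp(c_i,a_j)=\tp(b_i,a_j). \]
Since $N\geq 3$, the prescribed equalities form an equivalence relation on the variables, compatible with the prescribed types of pairs. The quotient is an $L$-structure in which every substructure with at most $N$ elements belongs to $\f$. So it belongs to $\f$, and the required points exist.
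\end{proof}

\subsection{The distal case}

\begin{proposition}\label{pr:distal}
Suppose that $M$ is distal, and that $(A,B)$ has finite rank.
\begin{enumerate}
\item If $F$ is finite, then $(A\cup F,B\cup F)$ has finite rank.
\item There is a consistent set $\Pi_{A,B}$ of formulas, in finitely many variables and with parameters in $A\cup B$, such that $B$ realizes $\sigma(\tp(B/A))$ whenever $\sigma\in\Aut(\UU)$ fixes some realization of $\Pi_{A,B}$. If $A$, $B$ and the structure $A\cup B$ are coded, then $\Pi_{A,B}$ is coded.
\end{enumerate}
Consequently, if $(A',B)$ also has finite rank, then every finite set that contains realizations of $\Pi_{A,B}$ and $\Pi_{A',B}$ controls $B$ over $A$ and $A'$.
\end{proposition}

\begin{proof}
(1) Each matrix of the new pair splits into finitely many blocks of the form $(\varphi(b,a,f))_{b,a}$. Here $b$ ranges over tuples from $B$, $a$ ranges over tuples from $A$, and $f$ is a fixed tuple from $F$. Suppose that some block has infinitely many distinct rows. Then some sequence of distinct rows converges pointwise to a function $\rho$. Recursively choose $b_i$ and $a_i$ so that the row of $b_i$ agrees with $\rho$ at $a_j$ for $j<i$, and differs from $\rho$ at $a_i$. Pass to a subsequence on which $\rho(a_i)$ is constant, and negate $\varphi$ if necessary. We get that $\varphi(b_i,a_i,f)$ holds, while $\varphi(b_i,a_j,f)$ fails for $j<i$.

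Fix $m$. The tuples $(a_{i_1},\ldots,a_{i_m})$, where $i_1<\dots<i_m$, realize finitely many types over $B$. By Ramsey's theorem, we can pass to a further subsequence on which they all realize the same type. For $S\subseteq\{1,\ldots,m\}$, put $a^S_k=a_{2k}$ if $k\in S$, and $a^S_k=a_{2k-1}$ otherwise. Let $\sigma_S\in\Aut(\UU)_B$ send $a^S_k$ to $a_{2k-1}$ for all $k\leq m$. Then
\[ \varphi(b_{2k},a_{2k-1},\sigma_Sf)\iff\varphi(b_{2k},a^S_k,f)\iff k\in S. \]
So tuples of the length of $f$ realize at least $2^m$ types over a set of size $O(m)$. But distality bounds the number of such types by a polynomial in the size of the set. This is a contradiction for large $m$.

(2) If $A$ is finite, let $\Pi_{A,B}$ say that its variables enumerate $A$. Otherwise, write $A$ as an increasing union of non-empty finite sets $A^i$. Let $r\geq 2$ bound the arities in $L$. Let $p$ be one of the finitely many types over $A$ realized by a tuple from $B$ of length at most $r$, and let $b_p$ be such a tuple. By distality, there are tuples $d^i$ from $A^i$, all of the same length, such that $\tp(b_p/d^i)$ implies $\tp(b_p/A^i)$. Passing to a subsequence, we can assume that all $(b_p,d^i)$ have the same type. Let $\theta_p(x,z)$ be a formula that isolates it, and put
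\[ \Pi_p(z)=\{\theta_p(b,z)\colon b \text{ is a tuple from } B \text{ realizing } p\}\cup\{\forall x\,(\theta_p(x,z)\to\psi(x))\colon\psi\in p\}. \]
Every finite subset of $\Pi_p$ is satisfied by $d^i$ for all large $i$. Let $\Pi_{A,B}$ be the union of the sets $\Pi_p$, taken in disjoint variables. It is consistent, and it is defined from $A$, $B$, the structure $A\cup B$, and finitely many tuples and formulas.

Suppose that $\sigma$ fixes a realization $d$ of $\Pi_p$. Then $\theta_p(x,d)$ implies $\sigma(p)$. Hence every tuple from $B$ that realizes $p$ also realizes $\sigma(p)$. If this holds for all $p$, then $B$ realizes $\sigma(\tp(B/A))$, by quantifier elimination.

For the last statement, $B$ itself realizes the set of formulas in the definition of control.
\end{proof}

\subsection{Extending a pair}
The following lemma is the only place where the Ramsey expansion is used.

\begin{lemma}\label{le:extend}
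Suppose that $M$ satisfies the assumptions of Theorem \ref{th:main}. Let $(A,B)$ have finite rank, and let $E\supseteq B$ be admissible. Then there is an embedding $e\colon E\to\UU$ that is the identity on $B$, and such that $(A,e[E])$ has finite rank.
\end{lemma}

\begin{proof}
Apply Proposition \ref{pr:binary} or \ref{pr:distal} with $A'=A$, to get a finite set $C$ that controls $B$ over $A$. After applying an automorphism of $\UU$, we can assume that $A\cup C\subseteq M$. Let $X$ be the set of complete types over $M$, in variables $(x_b)_{b\in E}$, that contain the diagram of $E$, and contain $g(\tp(B/A))$ for every $g\in G_C$.

The set $X$ is non-empty. Indeed, by control, some copy of $B$ in $\UU$ realizes all the types $g(\tp(B/A))$, and this copy extends to a copy of $E$. Moreover, $X$ is compact, and $G_C$ acts on it continuously. So the extremely amenable group $G^*_C$ fixes some $q\in X$.

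Let $E^*$ realize $q$, and let $B^*\subseteq E^*$ correspond to $B$. As $q$ is invariant, tuples from $M$ that lie in the same $G^*_C$-orbit have the same type over $E^*$. There are finitely many orbits in each length, so $(A,E^*)$ has finite rank. Finally, $B^*$ realizes $\tp(B/A)$. An automorphism that fixes $A$, and sends $B^*$ to $B$, takes $E^*$ to the required copy of $E$.
\end{proof}

\section{Two chains of small sets. Automatic continuity}

In this section $M$ satisfies the assumptions of Theorem \ref{th:main}.

\begin{proposition}\label{pr:chains}
After replacing $M$ by an isomorphic copy, there are rich chains $(A_n)$ and $(B_n)$ in $M$ such that, for every $n$,
\begin{enumerate}
\item the structure $E_n=A_n\cup B_n$ is coded, and $(A_n,B_n)$ has finite rank;
\item every coded consistent set of formulas, in finitely many variables and with parameters in $E_n$, is realized in $M$.
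\end{enumerate}
\end{proposition}

\begin{proof}
We construct an increasing sequence of coded admissible structures $E_m$, and increasing sequences of coded subsets $A_m$, $B_m$, so that $E_m=A_m\cup B_m$, and $(A_m,B_m)$ has finite rank. Start with empty sets. Each stage $n$ creates countably many tasks of the four kinds listed below. By the usual bookkeeping, each of them is performed at some stage $m\geq n$. By elementarity, it suffices to perform a task without regard to coding.

(i) \emph{Given $x\in E_n$, put $x$ in both chains.} Let $A_{m+1}=A_m\cup\{x\}$, and $B_{m+1}=B_m\cup\{x\}$.

(ii) \emph{Realize a given set of formulas as in \textup{(2)}.} Embed $E_m$ in $\UU$, and let $F$ be the set of coordinates of a realization. Let $A_{m+1}=A_m\cup F$, and $B_{m+1}=B_m\cup F$.

In both cases the new pair has finite rank, by Proposition \ref{pr:binary}(1) or \ref{pr:distal}(1).

(iii) \emph{Given a coded admissible $E\supseteq B_n$, embed it in the second chain over $B_n$.} Let $E'\supseteq B_m$ be an amalgam of $E$ and $B_m$ over $B_n$. Embed $E_m$ in $\UU$, and apply Lemma \ref{le:extend} to $(A_m,B_m)$ and $E'$. Let $B_{m+1}$ be the resulting copy of $E'$, and let $A_{m+1}=A_m$.

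(iv) \emph{Do the same for the first chain.} This is symmetric to (iii).

The union of the structures $E_m$ is admissible, and by (ii) it realizes all types over its finite subsets. So it is isomorphic to $M$. By (i), both sequences are chains in it. They are rich by (iii) and (iv).
\end{proof}

From now on $M$ is this copy, and $\UU$ is an extension of it. Let $\Lambda_1$ and $\Lambda_2$ be the groups of the chains $(A_n)$ and $(B_n)$, respectively.

\begin{lemma}\label{le:dense}
Let $U\leq\Lambda_1$ and $V\leq\Lambda_2$ be open subgroups, and let $\lambda\in\Lambda_2$. Then $U\lambda VU$ is somewhere dense in $G$.
\end{lemma}

\begin{proof}
We can assume that $U=(\Lambda_1)_A$ and $V=(\Lambda_2)_B$, where $A=A_n$ and $B=B_n$ for some $n$. Take $m\geq n$ with $\lambda[B]\subseteq B_m$. The pairs $(A,B)$ and $(A,\lambda[B])$ are contained in $(A_m,B_m)$, so they have finite rank. Hence $(\lambda^{-1}[A],B)$ has finite rank as well.

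There is a finite $C\subseteq M$ that controls $B$ over $A$ and $\lambda^{-1}[A]$. In the binary case this is Proposition \ref{pr:binary}(2). In the distal case, the sets $\Pi_{A,B}$ and $\Pi_{A,\lambda[B]}$ are coded, so they are realized in $M$ by some tuples $d$ and $d'$. By Proposition \ref{pr:distal}, we can let $C$ consist of the coordinates of $d$ and of $\lambda^{-1}d'$.

We show that the closure of $U\lambda VU$ contains $\lambda G_C$. Let $g=\lambda g_0$, where $g_0\in G_C$. Let $y$ be a finite tuple from $M$, and put $z=gy$. We need an element of $U\lambda VU$ that sends $y$ to $z$.

By control, some $B^*=\{b^*\colon b\in B\}\subseteq\UU$ realizes both $\tp(B/A)$ and $g_0^{-1}(\tp(B/\lambda^{-1}[A]))$. This means that the maps
\begin{align*}
e_1&\colon A\cup B\to\UU, & e_1(a)&=a, & e_1(b)&=b^*,\\
e_2&\colon A\cup\lambda[B]\to\UU, & e_2(a)&=g^{-1}a, & e_2(\lambda b)&=b^*
\end{align*}
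are well-defined embeddings. Taking $u=y$, we see that there exist an admissible structure $D$, embeddings $e_1\colon A\cup B\to D$ and $e_2\colon A\cup\lambda[B]\to D$, and a tuple $u$ from $D$, such that
\begin{itemize}
\item $e_1(b)=e_2(\lambda b)$ for all $b\in B$,
\item $\tp(u/e_1[A])=e_1(\tp(y/A))$, and $\tp(u/e_2[A])=e_2(\tp(z/A))$.
\end{itemize}
These conditions do not mention $g$. Their parameters are $A$, $B$, $\lambda\rest B$, $y$, $z$, and the structure on some $E_k$, all of which are coded. By elementarity, we can choose $D$, $e_1$, $e_2$ and $u$ to be coded.

Pull back the type of $u$ along $e_1$ and along $e_2$. We obtain coded types over $A\cup B$ and over $A\cup\lambda[B]$. By Proposition \ref{pr:chains}(2), they are realized in $M$ by tuples $y'$ and $z'$, respectively. The conditions above give
\[ \tp(y'/A)=\tp(y/A),\qquad \tp(y'/B)=\tp(\lambda^{-1}z'/B),\qquad \tp(z'/A)=\tp(z/A). \]
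By Lemma \ref{le:basic}(3), there are $\nu_3\in U$, $\nu_2\in V$ and $\nu_1\in U$ such that
\[ \nu_3y=y',\qquad \nu_2y'=\lambda^{-1}z',\qquad \nu_1z'=z. \]
Then $\nu_1\lambda\nu_2\nu_3$ sends $y$ to $z$.
\end{proof}

\begin{theorem}\label{th:product}
For all open subgroups $U\leq\Lambda_1$ and $V\leq\Lambda_2$, the set $UVUVU$ is a neighborhood of the identity in $G$. In particular, $G=\Lambda_1\Lambda_2\Lambda_1\Lambda_2\Lambda_1$.
\end{theorem}

\begin{proof}
Let $\mu\colon\Lambda_1\times\Lambda_2\times\Lambda_1\to G$ be the multiplication map, which is continuous. Every non-empty open subset of its domain contains a set of the form $\lambda_1U'\times\lambda V'\times U'\lambda_3$, where $U'$ and $V'$ are open subgroups. The image of this set is $\lambda_1(U'\lambda V'U')\lambda_3$. By Lemma \ref{le:dense}, it is somewhere dense. So the preimage under $\mu$ of a closed nowhere dense set is nowhere dense, and the preimage of a meager set is meager.

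It follows that $P=UVU=\mu[U\times V\times U]$ is non-meager. Being analytic, it has the Baire property. By Pettis' theorem \cite[Theorem 9.9]{Ke}, $P^{-1}P=UVUVU$ is a neighborhood of the identity. The last statement follows because $\Lambda_1$ is dense in $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $W\subseteq G$ be symmetric and $\sigma$-syndetic. By Lemma \ref{le:syndetic} and Theorem \ref{th:Lambda}, $W^{24}$ contains open subgroups $U\leq\Lambda_1$ and $V\leq\Lambda_2$. By Theorem \ref{th:product}, $W^{120}$ is a neighborhood of the identity in $G$. So $G$ is $120$-Steinhaus, and Theorem \ref{th:RS} gives automatic continuity.

Now let $H\leq G$ have index less than $2^{\aleph_0}$. By Theorem \ref{th:Lambda}, $H\cap\Lambda_i$ is open in $\Lambda_i$ for $i=1,2$. By Theorem \ref{th:product}, $H$ is open in $G$.
\end{proof}

\section{Applications}

\begin{corollary}\label{co:general}
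Let $M$ be as in Theorem \ref{th:main}.
\begin{enumerate}
\item Every isomorphism of $\Aut(M)$ onto a Polish group is a homeomorphism. In particular, if $M'$ is countable and $\omega$-categorical, and $\Aut(M')$ is isomorphic to $\Aut(M)$ as an abstract group, then $M'$ is bi-interpretable with $M$.
\item If $\Aut(M)$ is extremely amenable, then each of its actions by homeomorphisms of a non-empty compact metrizable space has a fixed point.
\item If $\Aut(M)$ is extremely amenable, then it is a product of five dense subgroups, each of which has ample generics in a finer Polish group topology.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) A continuous isomorphism between Polish groups is a homeomorphism. Countable $\omega$-categorical structures with topologically isomorphic automorphism groups are bi-interpretable \cite{AZ}.

(2) The homeomorphism group of a compact metrizable space is Polish, so the action is continuous.

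(3) Combine Theorem \ref{th:product} with Proposition \ref{pr:ample}.
\end{proof}

We return to the examples from \cite{KM}. A finite ordered boron tree can be viewed as the set of leaves of a finite rooted binary tree, ordered from left to right. Its relations determine, and are determined by, this ordered tree.

\begin{corollary}
Let $M$ be the universal ordered graph, ordered $K_n$-free graph, ordered tournament, ordered poset, or ordered boron tree. Then $\Aut(M)$ has the automatic continuity property and the small index property, and all conclusions of Corollary \ref{co:general} hold.
\end{corollary}

\begin{proof}
These groups are extremely amenable \cite{KPT,JLNW,J}. The first four structures are binary and finitely bounded. We check that the last one is distal.

Let $A$ be a non-empty finite set, and let $T$ be the tree it spans, with one extra edge below the root. A point $b\notin A$ branches off $T$ in the interior of an edge. The endpoints of this edge are determined by at most three points of $A$: two whose meet is the upper endpoint, and one more for the lower endpoint, unless the edge is the extra one. Given a $k$-tuple $\bar b$, let $A_0$ consist of these points, for all coordinates of $\bar b$ outside $A$, together with the coordinates that lie in $A$. Then $|A_0|\leq 3k$, and each of the edges just considered is also an edge of the tree spanned by $A_0$. A tuple that realizes $\tp(\bar b/A_0)$ branches off the same edges in the same pattern as $\bar b$. No point of $A$ branches off inside these edges, so the tuple realizes $\tp(\bar b/A)$.
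\end{proof}

Jasi\'nski, Laflamme, Nguyen Van Th\'e and Woodrow \cite{JLNW} found precompact Ramsey expansions of all countable homogeneous directed graphs. Thus we also obtain the following.

\begin{corollary}
The automorphism group of every countably infinite homogeneous directed graph with finitely bounded age has the automatic continuity property and the small index property.
\end{corollary}

\begin{remark}
Assumptions \textup{(1)} and \textup{(2)} of Theorem \ref{th:main} are used only through Propositions \ref{pr:binary} and \ref{pr:distal}. Their first parts fail for the random $3$-uniform hypergraph, where the link of a single new point can be an arbitrary graph between $A$ and $B$. To treat all extremely amenable groups in finite relational languages by this method, one would have to replace pairs of finite rank by a different class of pairs. We do not know whether this can be done.
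\end{remark}

\end{document}
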